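\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Universality of reflection for ordered interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $k$ ordered lattice interfaces that evolve by corner flips and interact, when they are close, through an arbitrary repulsive and non-degenerate local rule. The rule need not be reversible, monotone or gradient, and its invariant measure is in general unknown. We prove that the rescaled interfaces converge, from any continuous initial profile, to a system of stochastic heat equations with oblique reflection, and that the invariant measures converge as well. The limit retains one number for each pair of neighbouring interfaces: the proportion in which they share the reflection. The main step is a Boltzmann--Gibbs principle at contact points, which fill only a fraction $N^{-3/2}$ of space-time. It is obtained from a Lyapunov inequality and an exact coupling, used across length scales.
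\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the scaling limits of one-dimensional interfaces that cannot cross, such as the level lines of a random surface. An isolated interface fluctuates according to the stochastic heat equation. The ordering adds singular reflection terms, of the kind introduced by Nualart and Pardoux \cite{NP}. These terms are produced at the rare places where two interfaces touch, and there every detail of the microscopic dynamics matters. The question is how much of this detail survives in the limit.

Reflected equations have been derived for an interface above a wall by Funaki and Olla \cite{FO}, Zambotti \cite{Za}, and Etheridge and Labb\'e \cite{EL}. Two moving interfaces raise a new difficulty. Each one receives its own reflection measure, and the limit is not determined until the two measures are related. Their equality was left open in \cite{EL}. Labb\'e, Laslier, Toninelli and Zambotti \cite{LLTZ} proved it, in stationarity, for two interfaces under the tower dynamics of \cite{LRS,Wi}, by means of a general theorem on resolvents. They proposed the extension to $k$ interfaces, and pointed out a family of non-reversible variants of their rates. All these derivations use an explicit reversible measure, and \cite{LLTZ} also uses a monotone coupling that contracts the $L^1$ distance. A small change of the rates at contact points generally destroys both properties.

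We prove that neither property is needed. For every repulsive and non-degenerate local rule, the interfaces converge to the solution $u_1\ge\dots\ge u_k$ of
\begin{equation}\label{SPDE}
\begin{cases}
\partial_t u_j=\frac12\partial_x^2u_j+\xi_j+p_j\eta_j-(1-p_{j-1})\eta_{j-1},& 1\le j\le k,\\
\eta_j\ge0,\qquad \int (u_j-u_{j+1})\,d\eta_j=0,&1\le j<k,
\end{cases}
\end{equation}
where the $\xi_j$ are independent space-time white noises and $\eta_0=\eta_k=0$. The rule enters only through the numbers $p_j\in(0,1)$, and every value occurs. If we choose $m_j>0$ with
\begin{equation}\label{masses}
m_jp_j=m_{j+1}(1-p_j),
\end{equation}
then the reflection terms cancel in $\sum_jm_ju_j$. Thus a law of action and reaction, with effective masses $m_j$, holds at large scales even when the microscopic rule has none.

For particles in place of interfaces, the analogous limit is the system of Brownian motions with asymmetric collisions of Karatzas, Pal and Shkolnikov \cite{KPS}, where the weights \eqref{masses} already appear. For stochastic PDEs with oblique reflection in the continuum, see \cite{HL} and the references therein. A collision of two particles has no internal structure. A contact of two interfaces, on the other hand, is surrounded by a whole configuration, which was shaped by earlier contacts and is not close to any known equilibrium. The number $p_j$ is an average over these configurations. Since contacts fill a fraction $N^{-3/2}$ of space-time, the usual replacement lemmas say nothing about them.

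Our proof follows a contact from large scales down to small ones. A Lyapunov inequality shows that the configuration seen around a contact remains tight along the way. A coupling shows that two different configurations have a positive chance to produce exactly the same contacts. Together they force the ratio of the two reflection terms to converge. This is the scheme of Harris' ergodic theorem \cite{MT}, with the logarithm of the scale as time. It is also close in spirit to the ratio limit theorems of critical percolation \cite{GPS}. The coupling uses a feedback drift of finite entropy, an idea from the ergodic theory of stochastic PDEs \cite{Ha}. The fact that triple contacts carry no reflection is an analogue of a theorem of Reiman and Williams \cite{RW}.

The number $k$ is fixed throughout. We do not treat the two other regimes proposed in \cite{LLTZ}, namely $k$ of order $N$ and weak asymmetry. We also have no formula for $p_j$ in general.

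\subsection*{Organization of the paper}
Section \ref{S2} states the theorem and gives examples. Section \ref{S3} collects estimates at a single scale. The Lyapunov inequality is proved in Section \ref{S4} and the coupling in Section \ref{S5}. Section \ref{S6} deduces the Boltzmann--Gibbs principle for two interfaces, and Section \ref{S7} completes the proof.

\section{A universality theorem}\label{S2}

\subsection*{Assumptions on the dynamics}
Fix integers $k\ge2$ and $R\ge1$. For $N$ even, let $\Omega_N$ be the set of $k$-tuples $h_1\ge\dots\ge h_k$ of paths on $\{0,\dots,N\}$ with steps $\pm1$ that vanish at $0$ and $N$. When values outside this segment are needed to define the rates, we extend the paths by even reflection. The \emph{gaps} are $g_j=h_j-h_{j+1}$, with $g_0=g_k=\infty$. A path has a \emph{peak} at $x$ if its discrete Laplacian $\Delta h_j(x)$ is $-2$, and a \emph{valley} if it is $2$. Both are called \emph{corners}. To flip a corner is to add $\Delta h_j(x)$ to $h_j(x)$.

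A \emph{cluster} at $x\in\{1,\dots,N-1\}$ is a maximal interval $I$ of indices such that $g_j(x)\le R$ whenever $j,j+1\in I$. Its \emph{shape} is $(h_j(x+y)-h_{\min I}(x))_{j\in I,|y|\le R}$. A \emph{move} flips at $x$ some of the paths of one cluster, in such a way that the order is preserved. A \emph{rule} assigns to each move a non-negative rate, which depends only on $I$, on the shape and on the set of flipped paths. A path that is alone in its cluster is \emph{free} at $x$, and we require that free corners flip at rate $1/2$.

Let $\mathcal L$ be the generator of the resulting Markov chain $(h_t)$. The \emph{push} received by the $j$-th path is
\[
a_j(h,x)=\mathcal Lh_j(x)-\tfrac12\Delta h_j(x).
\]
It is bounded, and it vanishes where the path is free.

\begin{assumption}[Repulsion]\label{A1}
If $a_j(h,x)>0$ then $g_j(x)\le R$. If $a_j(h,x)<0$ then $g_{j-1}(x)\le R$.
\end{assumption}

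In words, the top path of a cluster is not pulled down and the bottom path is not pulled up. Some condition of this type is natural, since a local attraction can pin an interface \cite{CMT}.

\begin{assumption}[Non-degeneracy]\label{A2}
Every move that flips a single path has positive rate. For each $j<k$, the cluster $\{j,j+1\}$ has a shape with $a_j>0$ and a shape with $a_{j+1}<0$.
\end{assumption}

This excludes, for instance, paths that stay together forever once they coincide.

\subsection*{The limit}
Let $E$ be the space of ordered $k$-tuples of continuous functions on $[0,1]$ that vanish at $0$ and $1$, with the supremum distance. A solution of \eqref{SPDE} is a continuous $E$-valued process $u$, together with Radon measures $\eta_j$ on $(0,\infty)\times(0,1)$, such that \eqref{SPDE} holds there in the sense of distributions. We set $u^N(t,x)=N^{-1/2}h_{N^2t}(Nx)$, with linear interpolation in $x$.

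\begin{theorem}\label{main}
Under Assumptions \ref{A1} and \ref{A2}, there exist $p_1,\dots,p_{k-1}\in(0,1)$, where $p_j$ depends only on the rates of the cluster $\{j,j+1\}$, such that the following holds.
\begin{enumerate}
\item If $u^N(0)$ converges in law in $E$, then $u^N$ converges in law in $\mathbb D([0,\infty),E)$ to the unique solution of \eqref{SPDE}, started from the limiting law independently of the noises.
\item The chain on $\Omega_N$ has a unique invariant measure. After rescaling, it converges weakly to the unique invariant probability measure of \eqref{SPDE}. In particular, the stationary processes converge.
\end{enumerate}
\end{theorem}

The constant $p_j$ is characterized in Theorem \ref{BG}, which has two immediate consequences. If $(1-p)a_j+pa_{j+1}=0$ for all shapes of the cluster $\{j,j+1\}$, then $p_j=p$. If the rates of this cluster are invariant under $(h_j,h_{j+1})\mapsto(-h_{j+1},-h_j)$, then $p_j=1/2$.

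\subsection*{Examples}
The following rules have $R=1$.

\emph{Blocking.} All single flips that preserve the order have rate $1/2$, and there is no other move. Then $p_j=1/2$. For $k=2$ this is the model of \cite{EL} without drift, and the two reflection measures are indeed equal. The invariant measure is uniform, and converges to the law of $k$ non-colliding Brownian bridges \cite{Gi}. By Theorem \ref{main}, so does the invariant measure of \emph{every} rule with all $p_j=1/2$.

\emph{Towers.} A flip drags along the paths that block it, and has rate $1/(2n)$ if $n$ paths move. This is the $k$-interface model of \cite{LLTZ}, and $p_j=1/2$. The non-reversible variants given there for $k=2$ separate a common corner at rate $\alpha$ and flip it jointly at rate $(1-\alpha)/2$. They have the same limit for all $\alpha\in(0,1]$.

\emph{Oblique rules.} Add one move to the blocking rule. If a cluster consists of two paths with a common corner, they flip together at rate $\beta_\wedge$ for a peak and $\beta_\vee$ for a valley, where $\beta_\wedge,\beta_\vee\in(0,1/2)$. The two pushes are $(1-2\beta_\wedge,-2\beta_\wedge)$ at a peak and $(2\beta_\vee,2\beta_\vee-1)$ at a valley. The choice $2\beta_\vee=1-2\beta_\wedge=p$ gives $p_j=p$. In general $p_j$ depends on the relative frequency of common peaks and common valleys.

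\medskip
Uniqueness for \eqref{SPDE} follows from the energy argument of \cite{NP}, with weights.

\begin{lemma}\label{uniq}
Let $u,u'$ solve \eqref{SPDE} with the same noises. Then $\sum_jm_j(u_j-u_j')^2$ is bounded above by the Dirichlet heat flow of its initial value.
\end{lemma}

\begin{proof}
Each $w_j=u_j-u_j'$ is continuous, and $\nu_j=(\partial_t-\frac12\partial_x^2)w_j$ is a Radon measure. By mollification, $(\partial_t-\frac12\partial_x^2)w_j^2\le2w_j\nu_j$. By \eqref{masses} and the support condition,
\[
\sum_jm_jw_j\nu_j=\sum_{j<k}m_jp_j(w_j-w_{j+1})(\eta_j-\eta_j')\le0 .
\]
The maximum principle concludes.
\end{proof}

The argument is deterministic. Hence a solution on $[0,t]$ is a function of its initial value and of the noises up to time $t$. It is therefore unique in law and Markov, and it has at most one invariant probability measure. Existence will follow from the convergence.

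\section{Estimates at a single scale}\label{S3}

Constants $c,C$ may depend on $k$ and on the rule, and $\|\cdot\|_n$ is the norm of $L^n(\P)$. For $r\ge1$ put $W_r(y)=(1+y^2/r^2)^{1/2}$ and
\[
O_r(h,x)=1+\max_{j,\;0\le y\le N}\frac{|h_j(y)-h_j(x)|}{\sqrt r\,W_r(y-x)},\qquad G^j_r(h,x)=\frac{g_j(x)}{\sqrt r}.
\]
These are the oscillation and the $j$-th gap around $x$, measured at scale $r$.

A \emph{datum at scale $r$} is a triple $(N,h,x)$ with $h\in\Omega_N$ and $4r\le x\le N-4r$. The chain is then started from $h$. We describe space-time sets and test functions in the coordinates $(t/r^2,(y-x)/r)$, and we write $Q=(0,1)\times(-1,1)$. For a function $F(h,y)$ we set
\[
X_r(\varphi,F)=r^{-3/2}\sum_y\int_0^{r^2}\varphi\Big(\frac t{r^2},\frac{y-x}r\Big)F(h_t,y)\,dt .
\]
A sequence of data with $r\to\infty$ is \emph{bounded} if $O_r(h,x)$ is bounded. We allow $h$ to be random, in which case all moments of $O_r(h,x)$ must be bounded.

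\subsection{The maximum principle}
Let $P_t$ be the semigroup of $\frac12\Delta$ on $\{0,\dots,N\}$ with zero boundary values. We have $dh_j=(\frac12\Delta h_j+a_j)dt+dM_j$, where the $M_j(\cdot,y)$ are martingales. Therefore
\begin{equation}\label{mild}
\begin{gathered}
h_j(t)=P_th_j(0)+z_j(t)+\rho_j(t),\\
z_j(t)=\int_0^tP_{t-s}\,dM_j(s),\qquad\rho_j(t)=\int_0^tP_{t-s}\,a_j(h_s)\,ds .
\end{gathered}
\end{equation}
Fix any site $x$ and any $r\ge1$. Write $W=W_r(\cdot-x)$ and $\bar W=e^{t/r^2}W$. The \emph{source} of a function $\rho$ is $(\partial_t-\frac12\Delta)\rho$. Since $\Delta W\le r^{-2}$, the source of $\bar W$ is positive. This gives the following principle, for $\beta\ge0$ and $\rho$ absolutely continuous in time.

\smallskip
\noindent\textbf{(MP)} \emph{If $\rho$ has zero initial and boundary values, and $\rho\le\beta\bar W$ wherever its source is positive, then $\rho\le\beta\bar W$ everywhere.}

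\begin{lemma}\label{noise}
Let $Z=r^{-1/2}\max_{j,y}\sup_{t\le r^2}|z_j(t,y)|/W(y)$.
\begin{enumerate}
\item $\|Z\|_n\le C_n$ for all $n$, where $C_n$ depends on the rates only through an upper bound.
\item If $z_{j+1}-z_j\le\beta W$ on $[0,r^2]$ for all $j<k$, then $|\rho_j|\le3k(\beta+R)W$ on $[0,r^2]$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The martingales have bounded jumps and bounded jump rates, and different sites never jump together. The Burkholder--Davis--Gundy inequality and the standard $L^2$ estimates on the heat kernel give
\[
\|z_j(t,y)-z_j(t',y')\|_n\le C_n(1+|t-t'|^{1/4}+|y-y'|^{1/2}).
\]
As $dz_j=\frac12\Delta z_j\,dt+dM_j$, the oscillation of $z_j(\cdot,y)$ on a unit time interval also has bounded moments. By Kolmogorov's chaining argument, the supremum of $|z_j|$ over $[0,r^2]$ times any interval of length $r$ has $L^n$ norm at most $C_n\sqrt r$. Summing the $n$-th powers over such intervals with the weights $W^{-n}$ gives (1).

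By Assumption \ref{A1}, $\rho_k\le0$. At a point where $a_j>0$ we have $g_j\le R$, so that
\[
\rho_j-\rho_{j+1}=g_j-P_tg_j(0)+z_{j+1}-z_j\le(\beta+R)W .
\]
By (MP) and downward induction, $\rho_j\le(k-j)(\beta+R)\bar W$. The lower bound is symmetric.
\end{proof}

Whatever the initial configuration, we obtain
\begin{equation}\label{close}
|h_j(t,y)-P_th_j(0,y)|\le C(1+Z)\sqrt r\,W(y),\qquad t\le r^2 .
\end{equation}
Since $a_j$ is the source of $\rho_j$, a summation by parts also gives, for every datum,
\begin{equation}\label{net}
\|X_r(\varphi,a_j)\|_n\le C_{n,\varphi},\qquad\varphi\in C_c^\infty((0,1)\times(-3,3)).
\end{equation}

\begin{lemma}\label{osc}
Fix a datum at scale $r$, and write $O=O_r(h,x)$ and $G^j=G_r^j(h,x)$. Below, $(t,y)$ ranges over $t\le r^2$ and $|y-x|\le4r$.
\begin{enumerate}
\item If $t\ge\delta r^2$ and $1\le\ell\le r$, then $\|O_\ell(h_t,y)\|_n\le C_{n,\delta}(1+O\sqrt{\ell/r})$.
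\item $|h_j(t,y)-h_j(0,x)|\le C(O+Z)\sqrt r$. In particular, there is $K_0\ge2R$ such that if $G^j\ge K_0O$, then $\P(g_j\le G^j\sqrt r/2\text{ somewhere})\le C_n(G^j)^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f$ vanishes at $0$ and $N$, and that $|f-b|\le W_s(\cdot-y)$ for some constant $b$. Its odd periodic extension satisfies the same bound with a factor $3$. Random walk estimates on $\mathbb Z$ then give, for $t'\le s^2$,
\begin{equation}\label{grad}
|P_{t'}f-b|\le CW_s(\cdot-y),\qquad|P_{s^2}f(y')-P_{s^2}f(y)|\le C|y'-y|/s .
\end{equation}
The first bound and \eqref{close} prove (2).

For (1) we may assume $\ell\le\sqrt t$. Let $s_i=2^{-i}\sqrt t$ and $t_i=t-s_i^2$, and choose $m$ with $s_m\in[\ell,2\ell)$. Then
\[
h_t=P_th_0+\sum_{i<m}P_{s_{i+1}^2}\big(h_{t_{i+1}}-P_{t_{i+1}-t_i}h_{t_i}\big)+\big(h_t-P_{s_m^2}h_{t_m}\big).
\]
Apply \eqref{close} at scale $s_i$ from time $t_i$, and then \eqref{grad}. The contributions to $\|O_\ell(h_t,y)\|_n$ are at most $C_\delta O\sqrt{\ell/r}$ for the first term, $C_n\sqrt{\ell/s_i}$ for the $i$-th summand, and $C_n$ for the last term.
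\end{proof}

Let $J$ be a set of indices, and let $A_J$ be the event that each $g_j$, $j\in J$, is at most $R\sqrt r$ somewhere in the region of Lemma \ref{osc}. By part (2) and the Cauchy--Schwarz inequality, any random variable $X$ satisfies
\begin{equation}\label{far}
\E[|X|\one_{A_J}]\le C\|X\|_2\Big(\frac{O}{O+\sum_{j\in J}G^j}\Big)^5 .
\end{equation}

\subsection{Local equilibrium away from contacts}

\begin{lemma}\label{reach}
For every $M$ and every large enough $\ell$ there is $c(M,\ell)>0$ with the following property. For every datum at scale $\ell$ with $O_\ell+G^j_\ell\le M$, both $\E\int_0^1(a_j)_+(h_t,x)dt$ and $\E\int_0^1(a_{j+1})_-(h_t,x)dt$ are at least $c(M,\ell)$.
\end{lemma}

\begin{proof}
Let $h_i^+$ and $h_i^-$ be the highest and lowest paths that agree with $h_i$ outside $(x-\ell,x+\ell)$. Any configuration that agrees with $h$ outside this interval is connected to $h^-$ by single flips inside it: repeatedly flip a peak of the lowest path that is not yet minimal. These flips preserve the order and can be reversed.

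Take a shape given by Assumption \ref{A2}, and extend it to an ordered pair of paths $\pi_j\ge\pi_{j+1}$ with $\pi_j(x)=h_j(x)$. Put $\pi_i=+\infty$ for $i<j$ and $\pi_i=-\infty$ for $i>j+1$. The paths $(\pi_i\vee h_i^-)\wedge h_i^+$ are ordered. If $\ell$ is large compared with $M\sqrt\ell+R$, they have the cluster $\{j,j+1\}$ at $x$, with the chosen shape. With probability at least $c(M,\ell)$, the chain performs the necessary flips before time $1/2$, and no other move within distance $\ell+R$ of $x$ before time $1$.
\end{proof}

\begin{lemma}\label{LE}
Along a bounded sequence of data, the fraction of $[0,1]\times[-3,3]$ where some gap is at most $R$ tends to $0$ in probability. If $\varphi$ is continuous on this rectangle and zero outside, then $r^{-3/2}X_r(\varphi,\one_{\Delta h_j\ne0}-\frac12)\to0$ in probability.
\end{lemma}

\begin{proof}
We use induction on $j$, and by density we mean expected space-time average. If $\{g_{j-1}\le R\}$ has vanishing density, so does $(a_j)_-$, and then so does $(a_j)_+$ by \eqref{net}. By Lemma \ref{reach} and the Markov property, $\{O_\ell+G_\ell^j\le M\}$ has vanishing density for fixed $M$ and $\ell=\ell(M)$. By Lemma \ref{osc}, the density of $\{O_\ell>M-R\}$ is small when $M$ is large, uniformly in $\ell$. This proves the first claim.

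Let $\varphi$ be smooth and supported inside the rectangle. Put $\sigma_y=h_j(y+1)-h_j(y)$ and $S_m=r^{-3/2}X_r(\varphi,\sigma_y\sigma_{y+m})$. Where the path is free, neighbouring increments are exchanged at rate $1/2$. Apply Dynkin's formula to $r^{-3}\sum_y\varphi\sigma_y\sigma_{y+m}$. The martingale, the derivatives of $\varphi$ and the sites that are not free give negligible terms. We get $S_2-S_1\to0$, and $S_{m+1}-2S_m+S_{m-1}\to0$ for $m\ge2$. Hence $S_m-S_1\to0$ for each $m$. It follows that
\[
r^{-3/2}X_r\big(\varphi,m^{-2}(h_j(y+m)-h_j(y))^2\big)-S_1
\]
is at most $C/m+o(1)$ in absolute value. The first term is at most $C/m$ in $L^1$ by Lemma \ref{osc}, so $S_1\to0$. Finally $\one_{\Delta h_j(y)\neq0}=(1-\sigma_{y-1}\sigma_y)/2$. The general $\varphi$ follows by approximation.
\end{proof}

\subsection{Steering the interfaces}\label{steer}
Suppose that the rates of the free flips are multiplied by factors $1+\lambda$, where $|\lambda|\le1/2$ and $\lambda$ is predictable in some filtration. The relative entropy of the law of the modified chain with respect to the original one is at most $\E\int\sum\lambda^2dt$, the sum running over the available free flips. This follows from Girsanov's formula, and from Jensen's inequality if the filtration is larger than that of the chain. When this entropy stays bounded, events of vanishing probability for the original chain have vanishing probability for the modified one.

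Let $v_1,\dots,v_k$ be smooth functions with compact support in $(0,1]\times(-3,3)$, and set $\lambda_j=2r^{-3/2}(\partial_t-\frac12\partial_x^2)v_j$. To \emph{steer by $v$} is to multiply the rates of the free upward and downward flips of $h_j$ by $1+\lambda_j$ and $1-\lambda_j$ respectively. This has bounded entropy, and adds a drift $\lambda_j$ at each free corner.

Along a bounded sequence of data, Lemma \ref{LE} therefore still holds. It shows that the solution of the heat equation with this additional drift as source is $\sqrt r\,v_j+o(\sqrt r)$, uniformly and in probability. Indeed, the last $\delta r^2$ units of time contribute at most $C\delta\sqrt r$, and the remaining rescaled heat kernels are bounded and equicontinuous. Thus $z_j=\tilde z_j+\sqrt r\,v_j+o(\sqrt r)$, where $\tilde z_j$ is the stochastic convolution of the steered chain. Lemma \ref{noise}(1) applies to $\tilde z$. Hence there is a constant $C_0$, \emph{independent of $v$}, such that the event
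\begin{equation}\label{event}
\mathcal E=\{|z_j-\sqrt r\,v_j|\le C_0\sqrt r\,W\text{ on $[0,r^2]$, for all }j\}
\end{equation}
has probability at least $9/10$ for the steered chain when $r$ is large.

We fix once and for all the rectangles
\[
B=(0.8,0.9)\times(-\tfrac12,\tfrac12),\quad B^+=[0.7,1]\times[-\tfrac34,\tfrac34],\quad B^{++}=[0.1,1]\times[-\tfrac52,\tfrac52].
\]
We also fix smooth functions $\chi,\chi'$ with values in $[0,1]$. The first has compact support in $B$ and equals $1$ on $\{0.85\}\times[-\frac14,\frac14]$. The second has compact support in $(0,1]\times(-3,3)$ and equals $1$ on $B^{++}$.

\begin{lemma}\label{force}
For each $M$ there is $K_1(M)$ with the following property. Suppose that $O_r+G_r^j\le M$, that $v_j\ge v_{j+1}$ outside $B$, and that $v_j-v_{j+1}\le-K_1$ where $\chi=1$. Then $X_r(\one_B,(a_j-a_{j+1})_+)\ge1$ on $\mathcal E$, for $r$ large.
\end{lemma}

\begin{proof}
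Let $\rho^B\ge0$ have source $\one_B(a_j-a_{j+1})_+$ and zero initial and boundary values. The source of $\rho_j-\rho_{j+1}-\rho^B$ is positive only outside $B$, at points where $g_j\le R$. At such points \eqref{mild} gives $\rho_j-\rho_{j+1}\le R+2C_0\sqrt rW$. By (MP), $\rho_j-\rho_{j+1}\le\rho^B+C\sqrt rW$ everywhere. Where $\chi=1$, it follows that
\[
0\le g_j\le(CM-K_1)\sqrt r+\rho^B .
\]
Sum this over $|y-x|\le r/4$ at time $0.85r^2$. The sum of $\rho^B$ is at most the total mass of its source, which gives the claim for $K_1$ large.
\end{proof}

\begin{lemma}\label{contact}
For each $M$ there are $c,K>0$ such that, for $r$ large and every datum with $O_r+G^j_r\le M$,
\[
\E X_r\big(\one_B,\one\{g_j\le R\text{ and }\sqrt r\le g_i\le g_i(0,x)+K\sqrt r\text{ for all }i\ne j,\ 0<i<k\}\big)\ge c .
\]
\end{lemma}

\begin{proof}
It suffices to argue along a sequence of data. Steer with $v_j-v_{j+1}=-K_1\chi$, and $v_i-v_{i+1}=K_2\chi'$ for $i\ne j$. On $\mathcal E$, Lemma \ref{noise}(2) bounds all the $|\rho_i|$ by $C(K_1+C_0)\sqrt rW$, whatever $K_2\geq 0$ is. For $K_2$ large and then $K$ large, the conditions on the $g_i$ therefore hold throughout $B$. We conclude by Lemma \ref{force}, since $(a_j-a_{j+1})_+\le C\one_{g_j\le R}$, and since the entropy bound gives $\mathcal E$ a probability bounded below for the original chain.
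\end{proof}

\section{The configuration seen from a contact}\label{S4}

Contacts are rare, so the moment bounds of Lemma \ref{osc} do not prevent them from taking place where the oscillation is large. We exclude this with the function
\[
V_r^j=\frac{O_r^8}{(O_r+G_r^j)^4}.
\]
A box of scale $r$ where two paths are close should carry a contact time of order $r^{3/2}$. What matters in the next lemma is thus that $7/4>3/2$.

\begin{lemma}\label{Lyap}
There are $\theta\in(0,\frac12)$ and $M_0,C<\infty$ such that, for every datum at scale $r\ge1/\theta$,
\[
\E V^j_{\theta r}(h_{r^2},x)\le\tfrac12\theta^{7/4}V^j_r(h,x)+C\one\{O_r+G_r^j\le M_0\}.
\]
\end{lemma}

\begin{proof}
Write $O,G,V$ for the initial quantities at scale $r$, and $O',G',V'$ for those at time $r^2$ and scale $\theta r$. We always have $V'\le O'^4$, and $\|O'\|_n\le C_n(1+\sqrt\theta O)$ by Lemma \ref{osc}.

Suppose that $G\le K_0O$ and $O\ge\theta^{-1/2}$. Then $V\ge cO^4$ and $\E V'\le C\theta^2O^4\le C\theta^2V$.

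Suppose that $G>K_0O$ and $G\ge\theta^{-2}$. Then $V\ge O^8/(16G^4)$. Outside an event of probability $CG^{-10}$ we have $G'\ge G/(2\sqrt\theta)$. Hence
\[
\E V'\le16\theta^2G^{-4}\E O'^8+CG^{-5}(\E O'^8)^{1/2}\le C\theta^2V .
\]
The constants do not depend on $\theta$, which we choose so that $C\theta^2\le\frac12\theta^{7/4}$. In the remaining cases $O+G\le M_0:=2(1+K_0)\theta^{-2}$, and $\E V'$ is bounded.
\end{proof}

Consider now a bounded sequence of data at scale $L\to\infty$, and write $\av F_\varphi=\E X_L(\varphi,F)$. Let
\[
\mathcal T=\{\psi^{100}:\psi\in C_c^\infty(Q),\ \psi\ge0\}.
\]
Every non-negative $\varphi\in C_c(Q)$ is a uniform limit of elements of $\mathcal T$ supported in a fixed compact set.

\begin{proposition}\label{occ}
There are $r_0,C<\infty$, depending only on $k$ and the rule, such that the following holds for all $j<k$ as $L\to\infty$.
\begin{enumerate}
\item For $\varphi\in\mathcal T$ and fixed $r\ge r_0$,
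\[
\av{\one_{g_j\le R}}_\varphi+r^{-3/2}\av{V_r^j}_\varphi\le C\min\big(\av{(a_j)_+}_\varphi,\av{(a_{j+1})_-}_\varphi\big)+o(1).
\]
\item For every compact rectangle $\Lambda\subset Q$, $\av{\one_{g_j\le R}}_{\one_\Lambda}$ stays bounded.
\item For such $\Lambda$, $\limsup_{\varepsilon\to0}\limsup_{L\to\infty}(\varepsilon L)^{-3/2}\av{V^j_{\varepsilon L}}_{\one_\Lambda}<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $r_0\geq 1/\theta$ large enough for Lemmas \ref{reach} and \ref{contact} with $M=M_0$. For $\varphi=\psi^{100}$, set
\[
\Gamma=\av{\one_{g_j\le R}}_\varphi,\qquad \mathsf v(r)=r^{-3/2}\av{V_r^j}_\varphi,\qquad\mathsf n(r)=r^{-3/2}\av{\one\{O_r+G^j_r\le M_0\}}_\varphi .
\]
Let $r\le L^{9/10}$. A shift by at most $r^2$ in time and $r$ in space changes $\psi$ by at most $CL^{-1/10}$. The shifted $\varphi$ is then at most $2\varphi+CL^{-10}$, and is supported in a fixed compact subset of $Q$. On that set, Lemma \ref{osc} bounds $\E V^j_s$ uniformly in $1\le s\le L$. By the Markov property, Lemmas \ref{Lyap} and \ref{contact} give, for $r_0\le r\le L^{9/10}$ and $L$ large,
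\[
\mathsf v(\theta r)\le\theta^{1/4}\mathsf v(r)+C\mathsf n(r)+L^{-8},\qquad\mathsf n(r)\le C\Gamma+L^{-8}.
\]
Here $C$ depends neither on $\varphi$ nor on the data.

Fix $r\ge r_0$ and iterate up to a scale of order $L^{9/10}$. There $\mathsf v$ is at most of order $L^{3/2-27/20}=L^{6/40}$, while the accumulated factor is of order $L^{-9/40}$. Therefore
\begin{equation}\label{iter}
\mathsf v(r)\le C\sum_{n\ge1:\ r\theta^{-n}\le L^{9/10}}\theta^{n/4}\,\mathsf n(r\theta^{-n})+o(1)\le C\Gamma+o(1).
\end{equation}
Since $V^j_{r_0}\ge c$ where $g_j\le R$, we also have $\Gamma\le C\mathsf v(r_0)$. Use \eqref{iter} at $r=r_0$. For a large fixed $n_0$, the terms with $n>n_0$ contribute at most $\Gamma/2+o(1)$ to the resulting bound on $\Gamma$. Hence
\[
\Gamma\le C\sum_{n\le n_0}\mathsf n(r_0\theta^{-n})+o(1).
\]
Only finitely many fixed scales remain, and Lemma \ref{reach} applies to each of them. This proves (1).

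By \eqref{net} and Assumption \ref{A1}, $\av{(a_j)_+}_\varphi\le C_\varphi+C\av{\one_{g_{j-1}\le R}}_\varphi$. So (2) follows from (1) by induction on $j$.

For (3), iterate Lemma \ref{Lyap} from the scale $\varepsilon L$ to a scale of order $\delta L$, with $\delta$ small and fixed. At each step shift the rectangle backwards in time. All the rectangles stay in a compact subset of $Q$. The terms $\mathsf n$ are then bounded by Lemma \ref{contact} and (2), and the last term $\mathsf v$ is bounded by Lemma \ref{osc}.
\end{proof}

\section{An exact coupling}\label{S5}

In this section and the next, $k=2$. Then $a_1\ge0\ge a_2$, and we write $b=a_1-a_2$ for the total push. We drop the index $j=1$ from $g$, $G_r$ and $V_r$.

\begin{proposition}\label{couple}
Consider two sequences of data at the same scales $r\to\infty$, both with $O_r+G_r\le M$. Translate them so that both marked sites are $0$ and $h_1(0,0)=h_1'(0,0)=0$. There is a joint law of two processes $h,h'$ with the following properties.
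\begin{enumerate}
\item The laws of $h$ and $h'$ have bounded relative entropy with respect to the chains started from the two data.
\item For $r$ large, with probability at least $1/2$, $h=h'$ on $B^+$ and $X_r(\one_B,b)\ge1$.
\end{enumerate}
\end{proposition}

The idea is to keep the two paths of each copy apart around $B$. The dynamics is free there, and differences between the copies can be absorbed before they reach $B$.

We use two known facts. The symmetric exclusion process on a finite graph, started from a deterministic configuration, has a strongly Rayleigh law at every time. This property passes to marginals and implies negative correlations \cite{BBL}. Under a strongly Rayleigh law on $\{0,1\}^n$, a $1$-Lipschitz function $f$ satisfies $\P(|f-\E f|>s)\le5e^{-s^2/(48n)}$ \cite[Theorem 3.2]{PP}.

\begin{proof}
\emph{Step 1: construction.} Steer both copies by
\[
v_1=-v_2=K_2\chi'-(K_1+K_2)\chi,
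\]
where $K_1=K_1(M)$ is given by Lemma \ref{force}. The steering does not change the rates in $B^{++}\setminus B$. The constants $K_2,M',A$ will be chosen below.

Let $\mathcal W=[0.2,1]\times[-2,2]$, $D_j=h_j'-h_j$ and $\ell=\lfloor r^{1/100}\rfloor$. Let $\tau$ be the first time $t\ge0.2r^2$ at which one of the following holds:
\begin{enumerate}
\item[(i)] the gap of one copy has been at most $R$ somewhere in $B^{++}\setminus B$ by time $t$;
\item[(ii)] $|D_j(y)|>M'\sqrt r$ for some $j$ and some $|y|\le2r$;
\item[(iii)] some $h_j'$ has fewer than $\ell/10$ peaks, or fewer than $\ell/10$ valleys, in an interval of $\ell$ sites that is contained in $\mathcal W$ but not in $B^+$;
\item[(iv)] some $D_j$ is non-zero at a point of $B^+$.
\end{enumerate}
Outside $\mathcal W$, and after $\tau$, the copies move independently. Inside $\mathcal W$ and before $\tau$ we proceed as follows. In $B$ the copies have the same local shapes, and they make the same moves. Outside $B$ all paths are free, and $h_j,h_j'$ attempt their upward flips at the same times, and likewise their downward flips.

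We add a feedback on $h'$. Call a site \emph{good} for $j$ if $D_j>0$ and $h'_j$ has a peak there, or if $D_j<0$ and $h_j'$ has a valley there. Take a smooth $\vartheta$ with values in $[0,1]$, equal to $0$ on $[0.5,1]\times[-1,1]$ and to $1$ outside $[0.3,1]\times[-\frac32,\frac32]$. Set
\[
\varpi=\vartheta+r^{-1/10},\qquad\kappa=Ar^{-2}\varpi^{-2}.
\]
In $\mathcal W$ and before $\tau$, the path $h_j'$ flips at each good site at the additional rate $\kappa|D_j|$, which is $o(1)$. Writing $\gamma_j$ for the indicator of the good sites,
\begin{equation}\label{Ddrift}
\text{the drift of $|D_j|$ is at most }\tfrac12\Delta|D_j|-2\kappa|D_j|\gamma_j .
\end{equation}
Indeed, both sides vanish in $B$. At a free site with $D_j\ne0$, a jump cannot reverse the sign of $D_j$, whose drift without feedback is $\frac12\Delta D_j$. At a free site with $D_j=0$, the drift of $|D_j|$ is at most the number of neighbours where $D_j\ne0$, which is $\frac12\Delta|D_j|$.

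\smallskip
\emph{Step 2: there are enough good sites.} We need two deterministic bounds before time $\tau$. First, for an interval $I$ of $\ell$ sites in $\mathcal W$,
\begin{equation}\label{E1}
\sum_I|D_j|\le20\sum_I|D_j|\gamma_j+4\ell^2 .
\end{equation}
This is clear if $\max_I|D_j|\le4\ell$. Otherwise $D_j$, which is $2$-Lipschitz, has constant sign on $I$ and varies by a factor at most $2$, and we use that (iii) fails.

Second, if $D_j(y)\ne0$ and $|y|\le r$, there is a good site $y'$ with
\begin{equation}\label{E2}
|y'-y|\le2\ell\qquad\text{and}\qquad|D_j(y)|\le3\ell|D_j(y')| .
\end{equation}
Say $D_j(y)>0$. If $D_j>0$ on an interval of $\ell$ sites containing $y$, that interval contains a peak of $h_j'$. Otherwise the component of $\{D_j>0\}$ containing $y$ has fewer than $\ell$ sites. The path $h'_j$ enters it by an upward step and leaves it by a downward step, so it again contains a peak. The second inequality follows from $|D_j(y')|\ge2$ and the Lipschitz bound.

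\smallskip
\emph{Step 3: the differences are absorbed at bounded cost.} Take smooth functions $\omega,\varsigma$ with values in $[0,1]$. The first depends only on space, has compact support in $(-2,2)$, and equals $1$ on $[-\frac74,\frac74]$. The second equals $1$ on $B^+$ and vanishes outside $[0.6,1]\times[-0.9,0.9]$. Set
\[
w=\omega\,\varpi^{-2}\exp(r^{1/20}\varsigma),\qquad\mathcal A=\sum_{j,y}\kappa w|D_j|\gamma_j .
\]
For $|y|\le1.7r$, the functions $\kappa$ and $w$ vary by a factor at most $2$ over a distance $2\ell$. We bound $\sum_{j,y}|D_j|(\partial_t+\frac12\Delta)w$ before $\tau$, in three regions.

For $|y|>1.6r$ we have $(\partial_t+\frac12\Delta)w\le Cr^{-2}$. The contribution is at most $CM'r^{-1/2}$.

Within distance $\ell$ of the support of $\varsigma$, we have $\vartheta=0$ and $(\partial_t+\frac12\Delta)w\le CA^{-1}r^{-1/10}\kappa w$. By \eqref{E2}, the contribution is at most $CA^{-1}r^{-1/10}\ell^2\mathcal A=o(1)\mathcal A$.

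Elsewhere $(\partial_t+\frac12\Delta)w\le CA^{-1}\kappa w\le Cr^{-2+2/5}$. By \eqref{E1}, the contribution is at most $CA^{-1}\mathcal A+C\ell r^{-3/5}$.

Fix $A$ large. By \eqref{Ddrift}, the drift of $\sum_{j,y}w|D_j|$ before $\tau$ is at most $-\mathcal A+Cr^{-1/2}$, where $C$ now depends on $M'$. On the event $S=\{\tau>0.2r^2\}$, this sum starts from at most $Cr^{3/2}$. With $\bar\tau=\tau\wedge r^2$, we obtain
\begin{equation}\label{absorb}
\E\Big[\one_S\Big(\sum_{j,y}(w|D_j|)(\bar\tau,y)+\int_{0.2r^2}^{\bar\tau}\mathcal A\,dt\Big)\Big]\le Cr^{3/2}.
\end{equation}
As $w\ge\exp(r^{1/20})$ on $B^+$, the probability that $\tau\le r^2$ and (iv) holds at $\tau$ tends to $0$.

The entropy cost of the feedback is at most $C\E\int\sum\kappa^2D_j^2\gamma_j\,dt$, the integral running up to $\bar\tau$. Where $\omega=1$ we have $\kappa|D_j|\le Cr^{-3/2}w$, so this part is bounded by \eqref{absorb}. Elsewhere $\kappa^2D_j^2\le Cr^{-3}$. This proves (1), for every choice of $K_2$ and $M'$.

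\smallskip
\emph{Step 4: conditions (i) and (ii).} By (1), the discussion of Section \ref{steer} applies to $h'$, provided we include the feedback drift in the source of $\rho_j'$. The events \eqref{event} for the two copies hold together with probability at least $4/5$. We work on their intersection. By \eqref{mild}, $|D_j-(\rho'_j-\rho_j)|\le C_M\sqrt r$ in $\mathcal W$, where $C_M$ does not depend on $K_2$ or $M'$.

We have $\rho_1\ge0\ge\rho_2$. The source of $\rho_1'$ is negative only at points of $\mathcal W$ where $D_1>0$, and there $\rho_1'\ge-C_M\sqrt r$. By (MP), $\rho_1'\ge-C_M\sqrt r\,\bar W$ everywhere. Likewise $\rho'_2\le C_M\sqrt r\,\bar W$. For $K_2$ large, both gaps therefore exceed $\sqrt r$ on $B^{++}\setminus B$, and (i) does not occur.

Now $K_2$ is fixed, and Lemma \ref{noise}(2) gives $|\rho_j|\le C\sqrt rW$. Where the source of $\rho_1'$ is positive, either $g'\le R$, and then $\rho_1'\le\rho_2'+C\sqrt rW$, or $D_1<0$ at a point of $\mathcal W$, and then $\rho_1'\le\rho_1+C_M\sqrt r$. By (MP), $\rho_1'\le C\sqrt rW$, and likewise $\rho_2'\ge-C\sqrt rW$. These constants do not depend on $M'$. Hence (ii) does not occur if $M'$ is large.

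\smallskip
\emph{Step 5: condition (iii).} By (1), it suffices to consider the original chain started from the second datum. We show that, with probability tending to $1$, (iii) does not occur as long as the gap has stayed above $R$ in $B^{++}\setminus B$.

Fix $j$, a time $t$ and an interval $I$ as in (iii), and let $s=r^{1/2}$. From time $t-s$, run a path $\hat h$ that is free everywhere, starts from $h_j'(t-s)$, and uses the same clocks for the free flips. The sites within distance $r^{3/5}$ of $I$ lie in $B^{++}\setminus B$ during $[t-s,t]$. If the gap stays above $R$ there, then $\hat h$ and $h_j'$ agree around $I$ at time $t$, unless a chain of clock rings crosses this distance in time $s$. This has probability $o(r^{-n})$ for every $n$.

By Lemma \ref{osc}, $O_{\sqrt s}(h'_{t-s},y)\le r^{1/100}$ for all $y$ in or next to $I$, except with probability $o(r^{-n})$. Given such a configuration, \eqref{grad} shows that the increments of $\hat h(t)$ around $I$ have mean $o(1)$. These increments form a symmetric exclusion process. By negative correlation, each site of $I$ is a corner with probability at least $\frac12-o(1)$. By concentration, $I$ contains at least $\ell/4$ corners, except with probability $Ce^{-c\ell}$. Peaks and valleys alternate.

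We take a union bound over $j$, over $I$, and over a time grid of mesh $r^{-5}$. With probability tending to $1$, no step of this grid contains two moves in $|y|\le3r$. This proves the claim.

Altogether $\tau>r^2$ and $\mathcal E$ hold with probability at least $4/5-o(1)$. Lemma \ref{force} then gives (2).
\end{proof}

\section{The Boltzmann--Gibbs principle at contact points}\label{S6}

We still assume $k=2$, and we set $e_q=(1-q)a_1+qa_2=a_1-qb$.

\begin{theorem}\label{BG}
There is a unique $p\in(0,1)$ such that $\E|X_r(\varphi,e_p)|\to0$ for every $\varphi\in C_c(Q)$, along every bounded sequence of data.
\end{theorem}

We fix a smooth $\varphi_0\ge0$, supported in the interior of $B^+$ and equal to $1$ on $B$.

\begin{proof}
\emph{Step 1: bounds on the total push.} The sources $a_1$ and $a_2$ have a sign. Testing $\rho_1$ and $\rho_2$ against a spatial cut-off, Lemma \ref{noise} shows that the integral of $b$ over a box of duration $s^2$ and width $s$ has $L^n$ norm at most $C_ns^{3/2}$, provided the box is at distance at least $s$ from $\{0,N\}$. Consequently, if $S\subset Q$ is a time slab of duration $\delta\in[r^{-2},1]$,
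\begin{equation}\label{slab}
\|X_r(\one_S,b)\|_n\le C_n\delta^{1/4}.
\end{equation}
In particular, it is enough to treat deterministic data. By \eqref{far},
\begin{equation}\label{bV}
\E X_r(\varphi_0,b)\le C\Big(\frac{O_r}{O_r+G_r}\Big)^5\le C\min\Big(1,\frac{V_r}{O_r+G_r}\Big).
\end{equation}
By Proposition \ref{couple}, $\E X_r(\varphi_0,b)$ is bounded away from $0$ when $O_r+G_r$ is bounded and $r$ is large. This gives the uniqueness of $p$.

\smallskip
\emph{Step 2: the extreme ratios.} Let $I_-$ be the set of $q$ such that $\liminf\E X_r(\varphi,e_q)\ge0$ for all bounded sequences and all non-negative $\varphi\in C_c(Q)$. Define $I_+$ in the same way with $-e_q$. We have $0\in I_-$ and $1\in I_+$. By Step 1, $I_-=(-\infty,q_-]$ and $I_+=[q_+,\infty)$, with $q_-\le q_+$. We claim that, for such sequences and such $\varphi$,
\begin{equation}\label{neg}
\E\big[X_r(\varphi,e_{q_-})_-\big]\to0,\qquad\E\big[X_r(\varphi,e_{q_+})_+\big]\to0 .
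\end{equation}
Cut $Q$ into $n$ slabs of equal duration, and write accordingly $X_r(\varphi,e_{q_-})=\sum_iY_i$. Let $\bar Y_i$ be the expectation of $Y_i$ given the past at the bottom of its slab. We apply the definition of $I_-$ from that time, at the same scale $r$. The new datum is bounded in probability by Lemma \ref{osc}, and the sharp cut in time can be smoothed thanks to \eqref{slab}. Hence $\E(\bar Y_i)_-\to0$. Moreover, by orthogonality and by \eqref{slab} in $L^8$,
\[
\E\Big(\sum_i(Y_i-\bar Y_i)\Big)^2\le\big\|\max_i|Y_i|\big\|_2\,\Big\|\sum_i|Y_i|\Big\|_2\le Cn^{-1/8}.
\]
Letting $n\to\infty$ proves the first half of \eqref{neg}. The second is symmetric.

\smallskip
\emph{Step 3: a strict inequality at one scale.} Assume that $q_-<q_+$. Consider the following functions of the datum:
\[
F_r^-=\E X_r(\varphi_0,e_{q_-}),\qquad F_r^+=-\E X_r(\varphi_0,e_{q_+}).
\]
There are $\varepsilon_r\to0$ such that
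\begin{equation}\label{lower}
F_r^\pm\ge-\varepsilon_rV_r\qquad\text{for all data at scale }r.
\end{equation}
This follows from \eqref{bV} when $O_r+G_r$ is large. When $O_r+G_r$ is bounded, $V_r$ is bounded below and it follows from the definition of $I_\pm$.

Fix a large $M$. We claim that there are a sign and $\delta>0$ such that, for arbitrarily large $r$,
\begin{equation}\label{strict}
F_r^\pm\ge\delta\qquad\text{for all data with }O_r+G_r\le M .
\end{equation}
Otherwise there are two sequences of such data, at the same scales, with $F_r^-\to0$ along the first and $F_r^+\to0$ along the second. By \eqref{neg}, $X_r(\varphi_0,e_{q_-})\to0$ in probability for the first, and $X_r(\varphi_0,e_{q_+})\to0$ for the second. This remains true for the processes of Proposition \ref{couple}, by the entropy bound. But with probability at least $1/2$, the difference of these two variables is
\[
(q_+-q_-)X_r(\varphi_0,b)\ge q_+-q_- ,
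\]
a contradiction.

\smallskip
\emph{Step 4: the strict inequality passes to all larger scales.} Suppose that \eqref{strict} holds for $F_r^-$; the other case is symmetric. Take any bounded sequence at scale $L\to\infty$ and any $\varphi\in\mathcal T$, and keep $r$ fixed. Let $c_r=r^{-3/2}X_r(\varphi_0,1)$, which tends to $\int\varphi_0>0$ as $r\to\infty$. If $f$ is a linear combination of $a_1$ and $a_2$, and $F=\E X_r(\varphi_0,f)$ is seen as a function of $(h,y)$, then
\begin{equation}\label{average}
c_r\av f_\varphi=r^{-3/2}\av F_\varphi+o(1).
\end{equation}
This follows from the Markov property, the smoothness of $\varphi$ and \eqref{slab}.

Put $\mathsf n=r^{-3/2}\av{\one\{O_r+G_r\le M\}}_\varphi$. Proposition \ref{occ}(1) gives $r^{-3/2}\av{V_r}_\varphi\le C\av b_\varphi+o(1)$. With \eqref{average} and \eqref{bV}, we get
\[
\av b_\varphi\le C\mathsf n+CM^{-1}\av b_\varphi+o(1).
\]
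These constants depend only on the rule. We may therefore choose $M$ in Step 3 so that $\mathsf n\ge c\av b_\varphi-o(1)$. Now \eqref{average}, \eqref{lower} and \eqref{strict} yield
\[
c_r\av{e_{q_-}}_\varphi\ge\delta\mathsf n-C\varepsilon_r\av b_\varphi-o(1)\ge(c\delta-C\varepsilon_r)\av b_\varphi-o(1).
\]
Choose $r$ satisfying \eqref{strict} and so large that $c\delta>C\varepsilon_r$. The sequence of data and $\varphi\in\mathcal T$ were arbitrary, so $I_-$ contains a number larger than $q_-$. This is a contradiction.

Hence $q_-=q_+=:p$, and \eqref{neg} gives the convergence. Finally, Proposition \ref{occ}(1) shows that $\av b_\varphi\le C\min(p,1-p)\av b_\varphi+o(1)$ for $\varphi\in\mathcal T$. By Step 1 this forces $p\in(0,1)$.
\end{proof}

Arguing as for \eqref{lower}, we deduce that there are $\varepsilon_r\to0$ such that
\begin{equation}\label{BGV}
\E|X_r(\varphi_0,e_p)|\le\varepsilon_rV_r\qquad\text{for all data at scale }r .
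\end{equation}

\section{Proof of the universality theorem}\label{S7}

We return to general $k$. The rates of the cluster $\{j,j+1\}$ define a rule for two paths, which satisfies our assumptions. Let $p_j$ be the constant given by Theorem \ref{BG} for this rule. For part (1) of Theorem \ref{main}, it suffices to consider deterministic initial conditions that converge in $E$.

\smallskip
\emph{Step 1: tightness and the noise.} By \eqref{close} with $r=N$, the supremum of $|u^N|$ over a bounded time interval has bounded moments. Now apply \eqref{close} with $r=2\delta N$, around a grid of spacing $\delta N$ and from each time $s_i=i\delta^2N^2$. There are $O(\delta^{-3})$ boxes. With probability tending to $1$ as $\delta\to0$, uniformly in large $N$,
\[
|h_t-P_{t-s_i}h_{s_i}|\le\delta^{1/4}\sqrt N\qquad\text{for all $i$ and all }t\in[s_i,s_{i+3}].
\]
For fixed $\delta$, the rescaled functions $P_{t-s_i}h_{s_i}$ have tight moduli of continuity on $[s_{i+1},s_{i+3}]$. For $i=0$ this holds from time $0$, since the initial conditions converge uniformly. So $u^N$ is tight, with continuous limit points.

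Every point of $(0,\infty)\times(0,1)$ lies in the box $Q$ of a bounded sequence of random data, at a scale $L$ proportional to $N$. By Proposition \ref{occ}(2), the measures $N^{-3/2}\sum_y(a_j)_\pm(h_t,y)\,dt$, written in rescaled coordinates, are tight for the vague topology. The martingales $N^{-3/2}\sum_y\int\varphi\,dM_j$ have vanishing jumps. A free corner contributes $2\,dt$ to the bracket of $M_j$. By Lemma \ref{LE}, their brackets thus converge to $\int\varphi^2$, and the cross brackets converge to $0$.

By the martingale central limit theorem, every joint limit point satisfies
\begin{equation}\label{limit}
\partial_tu_j=\tfrac12\partial_x^2u_j+\xi_j+\mu_j,\qquad\mu_j=\mu_j^+-\mu_j^-,
\end{equation}
with independent white noises $\xi_j$. By Assumption \ref{A1}, the non-negative Radon measures $\mu_j^+$ and $\mu_j^-$ are carried by $\{u_j=u_{j+1}\}$ and $\{u_{j-1}=u_j\}$ respectively. We fix a limit point and, by Skorokhod's theorem, assume that the convergence is almost sure. In the next two steps we work in the coordinates of one of the boxes $Q$, with a compact rectangle $\Lambda\subset Q$ of interior $\Lambda^\circ$.

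\smallskip
\emph{Step 2: isolated contacts.} Let $U_j$ be the open set where $u_{j-1}>u_j$ and $u_{j+1}>u_{j+2}$, conditions involving a missing index being void. We claim that
\begin{equation}\label{pair}
\nu:=(1-p_j)\mu_j+p_j\mu_{j+1}\quad\text{vanishes on }U_j .
\end{equation}
Fix $r\ge r_0$. Let $Y(t,y)$ be the variable $X_r(\varphi_0,(1-p_j)a_j+p_ja_{j+1})$, computed from time $t$ around $y$. The measure $L^{-3/2}\sum_yc_r^{-1}r^{-3/2}Y(t,y)\,dt$ is a mollification, at a microscopic scale, of the discrete version of $\nu$. It therefore converges to $\nu$.

Suppose that $g_{j-1}(y)$ and $g_{j+1}(y)$ exceed $L^{1/4}$ at time $t$. These gaps then exceed $L^{1/4}/2$ within distance $L^{1/4}/4$ of $y$. Since the rates are bounded and have finite range, we can couple $(h_j,h_{j+1})$ with the two-path chain so that they agree within distance $r+R$ of $y$ for a time $r^2$, without meeting another path, except with probability $o(L^{-3})$. By \eqref{BGV}, the conditional expectation of $|Y(t,y)|$ is at most $\varepsilon_rV_r^j+o(L^{-3})$.

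On each compact subset of $U_j$, this condition on the gaps holds for large $L$. Lower semicontinuity of the total variation, Fatou's lemma and Proposition \ref{occ} give
\[
\E\,|\nu|(U_j\cap\Lambda^\circ)\le C\varepsilon_r\limsup_Lr^{-3/2}\av{V^j_r}_{\one_\Lambda}\le C\varepsilon_r .
\]
Letting $r\to\infty$ proves \eqref{pair}.

\smallskip
\emph{Step 3: triple contacts.} Let $T$ be the closed set $\{u_j=u_{j+1}=u_{j+2}\}$. We claim that $|\mu_i|(T)=0$ for every $i$. Let $\mu_i^\varepsilon$ be the mollification of $\mu_i$ by $\varphi_0/\int\varphi_0$ at parabolic scale $\varepsilon$. Let $T_\varepsilon$ be the set of points $(t,x)$ such that $[t,t+\varepsilon^2]\times[x-\varepsilon,x+\varepsilon]$ meets $T$. Then
\begin{equation}\label{lsc}
|\mu_i|(T\cap\Lambda^\circ)\le\liminf_{\varepsilon\to0}\int_{T_\varepsilon\cap\Lambda}|\mu_i^\varepsilon| .
\end{equation}
Indeed, the mollification of $\one_T\mu_i$ vanishes outside $T_\varepsilon$ and converges to $\one_T\mu_i$. The contribution of $\one_{T^c}\mu_i$ is at most the $|\mu_i|$-measure of $\{0<\operatorname{dist}(\cdot,T)\le3\varepsilon\}$ near $\Lambda$, which tends to $0$.

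Put $r=\varepsilon L$. The value $\mu_i^\varepsilon(t,x)$ is, up to a constant factor, the limit of $\varepsilon^{-3/2}X_r(\varphi_0,a_i)$ computed from the corresponding point. On $T_\varepsilon$, the event $A_{\{j,j+1\}}$ of \eqref{far} holds for large $L$. For every $M$,
\[
\Big(\frac{O_r}{O_r+G_r^j+G_r^{j+1}}\Big)^5\le\one\{O_r+G_r^j+G_r^{j+1}\le M\}+\frac{V_r^j}M .
\]
We combine Fatou's lemma, \eqref{net}, \eqref{far} and Proposition \ref{occ}(3), and we apply Lemma \ref{contact} to the indicator. For small $\varepsilon$ this gives
\[
\E\int_{T_\varepsilon\cap\Lambda}|\mu_i^\varepsilon|\le\frac CM+C_M\liminf_{L\to\infty}\big\langle\one\{g_j\le R,\ \sqrt{\varepsilon L}\le g_{j+1}\le K\sqrt{\varepsilon L}\}\big\rangle_{\one_{\Lambda'}},
\]
where $K=K(M)\ge2$ and $\Lambda'\subset Q$ is a slightly larger compact rectangle.

Take $\varepsilon=K^{-3n}$. The events in the last term are disjoint for different $n$. By Proposition \ref{occ}(2) and Fatou's lemma, that term is summable in $n$, so it tends to $0$. By \eqref{lsc}, $\E|\mu_i|(T\cap\Lambda^\circ)\le C/M$. As $M$ is arbitrary, the claim follows.

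\smallskip
\emph{Step 4: identification of the limit.} On $U_j$ we have $\mu_j=\mu_j^+$ and $\mu_{j+1}=-\mu_{j+1}^-$. Hence $\eta_j:=\one_{U_j}(\mu_j-\mu_{j+1})$ is non-negative and carried by $\{u_j=u_{j+1}\}$. By \eqref{pair}, $\mu_j=p_j\eta_j$ and $\mu_{j+1}=-(1-p_j)\eta_j$ on $U_j$. By Step 3, $\mu_j$ is carried by the two disjoint sets $U_j\cap\{u_j=u_{j+1}\}$ and $U_{j-1}\cap\{u_{j-1}=u_j\}$. Thus \eqref{limit} is \eqref{SPDE}, and Lemma \ref{uniq} completes the proof of part (1).

\smallskip
\emph{Step 5: invariant measures.} Single flips connect $\Omega_N$, as in the proof of Lemma \ref{reach}, so the chain has a unique invariant measure. Start it from this measure. For large $N$, the operator $P_{N^2}$ contracts the supremum norm by a factor $1/2$. By stationarity and \eqref{close} with $r=N$,
\[
\big\|\max|h|\big\|_n\le\tfrac12\big\|\max|h|\big\|_n+C_n\sqrt N .
\]
The supremum of $|u^N(0)|$ therefore has bounded moments. The argument of Step 1 then shows that $u^N(1)$, which has the same law as $u^N(0)$, is tight in $E$. By part (1), every limit point of its law is invariant for \eqref{SPDE}. By Lemma \ref{uniq} there is only one such measure. This proves part (2). \qed

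\end{document}
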